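\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Strict convexity and propagation of singularities]{Strict convexity and propagation of singularities for Monge-Amp\`ere type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when strict convexity controls second derivatives for Monge-Amp\`ere type equations whose matrix is regular but need not come from a cost or a generating function. In dimension three, singularities of limits of classical solutions propagate along characteristics. For prescribed Gauss curvature in a Riemannian four-manifold, they propagate along geodesics. In every higher dimension we construct a singular hypersurface of constant Gauss curvature, in an analytic manifold, which contains no geodesic segment. We also find the sharp H\"older exponent for the gradient above which propagation is restored.
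\end{abstract}

\maketitle

\section{Introduction}

We study the connection between strict convexity and regularity for equations of Monge-Amp\`ere type,
\begin{equation}\label{MA}
\det[D^2u-A(\cdot,u,Du)]=B(\cdot,u,Du),
\end{equation}
in a bounded domain $\Omega\subset\mathbb R^n$, $n\ge2$. The symmetric matrix $A\in C^3(\mathcal U)$ and the positive function $B\in C^2(\mathcal U)$ are given on an open set $\mathcal U\subset\mathbb R^n\times\mathbb R\times\mathbb R^n$, with points $(x,z,p)$. All our solutions are \emph{elliptic}, meaning that $w=D^2u-A(\cdot,u,Du)>0$, and their jets $J_1[u]=(\cdot,u,Du)$ take values in a fixed compact set $\mathcal U_0\subset\mathcal U$. Upper indices on $A$ denote derivatives in $p$. Our only structure condition is that $A$ be \emph{regular}:
\begin{equation}\label{reg}
A^{lm}_{ij}\xi_i\xi_j\eta_l\eta_m\ge0\quad\text{in }\mathcal U\text{ whenever }\xi\cdot\eta=0.
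\end{equation}
This is the weak form A3w \cite{TW} of the condition of Ma, Trudinger and Wang \cite{MTW}. It is necessary for regularity in optimal transportation \cite{Lo}.

When $A=0$, Pogorelov's estimate \cite{Po} bounds $D^2u$ in terms of a modulus of strict convexity, and Caffarelli \cite{Ca} showed that a line segment in the graph of a solution cannot end in the interior. This theory has been extended to matrices arising from a cost function \cite{LT,FKM} or a generating function \cite{GK,Ra,T1,T2}; see also \cite{JLLS} for recent boundary estimates in the cost case. These extensions replace affine functions by solutions of the overdetermined system $D^2g=A(\cdot,g,Dg)$. For a general regular matrix that system has no solutions, and the known estimates assume a barrier, a subsolution, or the strict form of \eqref{reg} \cite{TW,JTY,MTW}.

The main geometric example is the equation of prescribed Gauss curvature in a Riemannian manifold of dimension $n+1$. In Euclidean and hyperbolic space, a limit of smooth solutions is smooth away from the geodesic segments it contains \cite{Sm2,Sm3}. In a general manifold, Smith \cite[Appendix A]{Sm1} proved smoothness under \emph{functional} strict convexity, a hypothesis requiring a suitable strictly convex function on the ambient space. He observed that this follows from strict convexity in space forms. To our knowledge it has remained open, for $n\ge3$, whether strict convexity itself suffices.

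We show that it does when $n=3$ and does not when $n\ge4$. The place of line segments is taken by the \emph{characteristics} of $A$. These are the curves $(x,z,p)(t)$ in $\mathcal U$ with $\dot x\ne0$ and
\begin{equation}\label{char}
\dot z=p\cdot\dot x,\qquad \dot p_i=A_{ij}\dot x_j,\qquad \ddot x_l=-A^l_{ij}\dot x_i\dot x_j,
\end{equation}
together with their reparametrizations. They project to $c$-segments in optimal transportation and to geodesics in the Gauss curvature problem. Length will always mean the length of $x(t)$.

For $n=3$ we prove that every singular point of a limit of classical solutions lies on a characteristic which remains in the graph, and in the singular set, for as long as it remains over $\Omega$ (Theorem \ref{prop}). For $n\ge4$ the same is true if the limit is $C^{1,\alpha}$ with $\alpha>1-2/(n-1)$, and it can fail at the critical exponent (Theorem \ref{example}). Our results concern classical solutions and their limits; we do not treat generalized solutions with rough right hand sides.

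Section 2 derives a maximum principle on the singular set from a local Pogorelov estimate. Section 3 contains the propagation theorem. In Section 4 we apply it to interior and global second derivative estimates and to Gauss curvature, and Section 5 gives the counterexamples.

\section{A local Pogorelov estimate}

Positive constants $C,c$ may depend on $n,A,\mathcal U,\mathcal U_0$ and $|\log B|_{2;\mathcal U_0}$. For a $C^2$ function $\phi(x,z)$, set
$$
H_{ij}[\phi]=\phi_{ij}+\phi_{iz}p_j+\phi_{jz}p_i+\phi_{zz}p_ip_j+\phi_zA_{ij}-A^l_{ij}(\phi_l+\phi_zp_l).
$$
Then $\ddot\phi=H[\phi]\dot x\cdot\dot x$ along solutions of \eqref{char}. Moreover $\eta=\phi(\cdot,u)$ satisfies
\begin{equation}\label{H}
D_{ij}\eta-A^l_{ij}D_l\eta=H_{ij}[\phi]+\phi_zw_{ij}.
\end{equation}

The first lemma adapts the small domain estimate of \cite[Lemma 3.3]{T1} and \cite[Theorem 2.1(ii)]{T2}, which builds on \cite{LT,TW}. As in \cite{Sm1}, the cut-off comes from a convex function of $(x,z)$. We write $\lambda$ for the largest eigenvalue of $w$.

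\begin{lemma}\label{pog}
There are constants $r_0,\beta>0$ with the following property. Let $V\subset B_{r_0}(x_1)$ be open, let $u\in C^4(V)\cap C^2(\bar V)$ be an elliptic solution of \eqref{MA}, and suppose $H[\phi]\ge0$ on $J_1[u](V)$. Then $\eta=\phi(\cdot,u)$ satisfies
\begin{equation}\label{pogest}
\sup_V\eta_+^\beta\lambda\le C\big(1+\sup_{\partial V}\eta_+^\beta\lambda\big),
\end{equation}
where $C$ depends also on the $C^1$ norm of $\phi$.
\end{lemma}

\begin{proof}
Let $[w^{ij}]=w^{-1}$ and $\mathcal T=\operatorname{tr}w^{-1}$, so that $\mathcal T\ge c$. Put
$$L=w^{ij}(D_{ij}-A^l_{ij}D_l)-(\log B)_{p_l}D_l.$$
Maximize
$$
v=\log(w\xi\cdot\xi)+\beta\log\eta+\tau|Du|^2+\kappa|x-x_1|^2
$$
over $|\xi|=1$ and $x\in\bar V$ with $\eta>0$. We may assume that the maximum occurs in $V$, at a point where $\lambda\ge1$, $w$ is diagonal and $\xi=e_1$.

We have $Lu=O(\mathcal T)$, and one differentiation of \eqref{MA} gives $LD_lu=O(\mathcal T)$. Hence, using \eqref{H} and taking $r_0$ small,
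\begin{gather*}
L|Du|^2\ge\lambda-C\mathcal T,\qquad L|x-x_1|^2\ge\mathcal T-C,\qquad L\eta\ge-C,\\
|L[A_{11}(\cdot,u,Du)]|\le C(\lambda+\mathcal T).
\end{gather*}
A second differentiation gives
$$
LD_{11}u\ge\sum_{i,j}w^{ii}w^{jj}(D_1w_{ij})^2+\lambda^2\sum_iw^{ii}A^{11}_{ii}-C\lambda(\lambda+\mathcal T).
$$
By \eqref{reg}, $A^{11}_{ii}\ge0$ for $i>1$. Also $D_1w_{1i}=D_iw_{11}+O(\lambda)$. Keeping the terms of the first sum with $i=1$ or $j=1$, we obtain
$$
L\log w_{11}\ge\frac12\sum_{i>1}w^{ii}(D_i\log w_{11})^2-C(\lambda+\mathcal T).
$$
Since $Dv=0$, for $\tau,\kappa\ge1$ we have
$$
\beta\sum_{i>1}w^{ii}\frac{(D_i\eta)^2}{\eta^2}\le\frac2\beta\sum_{i>1}w^{ii}(D_i\log w_{11})^2+\frac{C(\tau^2+\kappa^2)}{\beta}(\lambda+\mathcal T).
$$
Choosing $\tau$, then $\kappa$, then $\beta$ large, we arrive at
$$0\ge Lv\ge\lambda-C\big(1+\eta^{-1}+\lambda^{-1}\eta^{-2}\big).$$
Thus $\eta\lambda\le C$ at the maximum, and \eqref{pogest} follows.
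\end{proof}

Now let $u_k\in C^4(\Omega)$ be elliptic solutions of \eqref{MA}, with right hand sides $B_k$ such that $|\log B_k|_{2;\mathcal U_0}$ is bounded. Suppose that $u_k\to u$ locally uniformly. Fix $M>0$ with $A+MI\ge2I$ on $\mathcal U_0$. Then $u_k+M|x|^2/2$ and $u+M|x|^2/2$ are locally convex, and we write $\partial u$ for the subdifferential of the semiconvex function $u$.

We use two standard facts about convergent convex functions. First, each $p\in\partial u(x)$ is a limit of $Du_k(x_k)$ with $x_k\to x$. Hence the compact convex set $\{(x,u(x))\}\times\partial u(x)$ lies in $\mathcal U_0$. Second, any neighbourhood of this set contains $J_1[u_k](x')$ for $x'$ near $x$ and $k$ large.

Given numbers $m_k\ge1$, we define the \emph{singular set}
$$
Z=\Big\{x\in\Omega:\ \sup_k\sup_V|D^2u_k|/m_k=\infty\text{ for every neighbourhood }V\text{ of }x\Big\}.
$$
It is closed in $\Omega$. Except in Theorem \ref{global} we will take $m_k=1$. In that case the Evans--Krylov estimate \cite[Theorem 17.14]{GT} shows that $u_k\to u$ in $C^2_{\rm loc}(\Omega\setminus Z)$, and that $u$ is elliptic there.

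\begin{lemma}\label{max}
Let $x_0\in Z$ and let $\phi$ be $C^2$ near $(x_0,u(x_0))$. If the restriction of $\phi(\cdot,u)$ to $Z$ has a local maximum at $x_0$, then there are $\bar p\in\partial u(x_0)$ and a unit vector $\zeta$ with
$$H[\phi](x_0,u(x_0),\bar p)\zeta\cdot\zeta\le0.$$
\end{lemma}

\begin{proof}
Suppose not, and put $\tilde\phi=\phi-\phi(x_0,u(x_0))-|x-x_0|^4+r^4/2$. For $r$ small and $k$ large, $H[\tilde\phi]>0$ on $J_1[u_k](B_r(x_0))$. The compact subset of $\partial B_r(x_0)$ where $\tilde\phi(\cdot,u)\ge-r^4/4$ does not meet $Z$, so $|D^2u_k|/m_k$ is bounded on it. For large $k$ it contains all points of $\partial B_r(x_0)$ where $\tilde\phi(\cdot,u_k)>0$. Lemma \ref{pog} then bounds $|D^2u_k|/m_k$ near $x_0$, a contradiction.
\end{proof}

\section{Propagation of singularities}

We keep the sequence $u_k$, its limit $u$ and the set $Z$ from Section 2.

\begin{theorem}\label{prop}
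{\rm(i)} Suppose that $n=3$, or that $n\ge4$ and $u\in C^{1,\alpha}(\Omega)$ with $\alpha>1-2/(n-1)$. Then over each point of $Z$ there passes a characteristic along which
$$x\in Z,\qquad z=u(x),\qquad p\in\partial u(x),$$
and which in each direction either has infinite length or tends to $\partial\Omega$.

{\rm(ii)} If $n=2$, or $u\in C^{1,\alpha}(\Omega)$ with $\alpha>1-2/n$, then $Z$ is empty.
\end{theorem}

Part (ii) comes from the same proof. It is the analogue, for regular $A$, of the Heinz--Lewy estimate \cite{Sc} and of Urbas' criterion \cite{Ur}. The only properties of $Z$ that we use are its closedness and the conclusion of Lemma \ref{max}.

The idea is to measure, at a singular point, the set of slopes which almost support $u$. We show that it is wide in $n-1$ directions, and that the remaining direction is carried along by \eqref{char}.

We work near a fixed point $x_*\in\Omega$. Let $\mathcal N\subset\subset\mathcal U$ be a convex neighbourhood of $\{(x_*,u(x_*))\}\times\partial u(x_*)$. Choose $r$ so that $B_{2r}(x_*)\subset\subset\Omega$ and, for large $k$, the jets of $u_k$ over $B_{2r}(x_*)$ lie in a fixed compact subset of $\mathcal N$. Constants may now depend on these choices and on $u$, but not on $k$ or on the parameters $h,\Lambda$ below. For $x\in B_r(x_*)$ define
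\begin{align*}
\sigma_k(x,z,p)&=\max_{|y|\le r}\big\{z+p\cdot y-\tfrac M2|y|^2-u_k(x+y)\big\},\\
\sigma(x,p)&=\max_{|y|\le r}\big\{u(x)+p\cdot y-\tfrac M2|y|^2-u(x+y)\big\}.
\end{align*}
The function $\sigma$ is continuous, nonnegative and convex in $p$, and it vanishes exactly when $p\in\partial u(x)$.

The expressions in braces have Hessian at most $-2I$ in $y$. So if $|u_k-u|\le h$ on $B_{2r}(x_*)$ and $\sigma_k(x,u(x),p)\le6h$, then $\sigma_k\ge-h$ and the maximizer satisfies $|y|^2\le7h$. For small $h$ it is therefore interior,
$$p=Du_k(x+y)+My,\qquad (x,u(x),p)\in\mathcal N,$$
and $\sigma_k$ is $C^2$ near this point. In the same way, small values of $\sigma$ do not depend on $r$.

\begin{lemma}\label{key}
Let $x\in B_r(x_*)$, $z=u(x)$, $\bar p\in\partial u(x)$ and $|\zeta|=1$. Let $x(t),z(t)$ be given by the solution of \eqref{char} starting at $(x,z,\bar p)$ with $\dot x(0)=\zeta$. There is a vector field $b(p)$, with $C^1$ norm at most $C$, having the following property. Suppose that $h$ is small, $|u_k-u|\le h$ and $\sigma_k(x,z,p)\le6h$, and put
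\begin{equation}\label{pt}
p(t)=p+tA(x,z,p)\zeta+\tfrac12t^2b(p).
\end{equation}
Then at $t=0$ the derivatives of $\sigma_k(x(t),z(t),p(t))$ satisfy
\begin{equation}\label{keyest}
|\dot\sigma_k-(\bar p-p)\cdot\zeta|\le C\sqrt h,\qquad
\ddot\sigma_k\le C|\dot\sigma_k|+Ch-\frac{\mu}{1+\mu}.
\end{equation}
Here $\mu$ is the least eigenvalue of the matrix $w$ of $u_k$ at $x+y$, and $y$ is the maximizer.
\end{lemma}

\begin{proof}
Write $A=A(x,z,p)$, $a=A\zeta\cdot\zeta$ and $q=Du_k(x+y)=p-My$. Differentiating the maximum gives
\begin{equation}\label{first}
\dot\sigma_k=(\bar p-p)\cdot\zeta+y\cdot(A+MI)\zeta,
\end{equation}
which proves the first estimate. It also gives
$$
\ddot\sigma_k=\ddot z-q\cdot\ddot x+b\cdot y+\max_v\big\{2A\zeta\cdot v-M|v|^2-D^2u_k(x+y)(\zeta+v)\cdot(\zeta+v)\big\}.
$$
At $x+y$ write $D^2u_k=w+\bar A$. Since $u_k(x+y)=z+p\cdot y+O(h)$, we have $|\bar A-A|\le C\sqrt h$ and
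$$\bar A\zeta\cdot\zeta=a+y\cdot(a_x+a_zp-Ma_p)+O(h).$$
As $\bar A+MI\ge2I$, the maximum over $v$ is at most
$$
-\bar A\zeta\cdot\zeta+Ch-\min_v\{\mu|\zeta+v|^2+|v|^2\}=-\bar A\zeta\cdot\zeta+Ch-\frac\mu{1+\mu}.
$$
By \eqref{char}, $\ddot x=-a_p(\bar p)$ and $\ddot z=a(\bar p)+\bar p\cdot\ddot x$. Hence
\begin{equation}\label{second}
\ddot\sigma_k\le-E+y\cdot(b-b_0)+Ch-\frac\mu{1+\mu},
\end{equation}
where
\begin{align*}
E&=a(p)-a(\bar p)-a_p(\bar p)\cdot(p-\bar p),\\
b_0&=a_x+a_zp-M\big(a_p(p)-a_p(\bar p)\big).
\end{align*}
Let $e=p-\bar p$ and $e'=e-(e\cdot\zeta)\zeta$. By \eqref{reg}, $a_{pp}(e',e')\ge0$. Taylor's formula then gives $E\ge\gamma(p)\,e\cdot\zeta$, with the $C^1$ function
$$\gamma(p)=\int_0^1(1-s)\,a_{pp}(\bar p+se)(\zeta,e+e')\,ds.$$
By \eqref{first}, $-E\le\gamma\dot\sigma_k-\gamma\,y\cdot(A+MI)\zeta$. Taking $b=b_0+\gamma(A+MI)\zeta$ in \eqref{second} completes the proof.
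\end{proof}

For $2\le d\le n$, let $\mathcal O_d$ be the open set of points $\theta=(x,z,p,\nu_1,\dots,\nu_d)$ with $x\in\Omega$, $(x,z,p)\in\mathcal U$ and $\nu_1,\dots,\nu_d\in\mathbb R^n$ linearly independent. We always put $\nu_0=0$. Let $\mathcal S_d$ consist of those $\theta\in\mathcal O_d$ with $z=u(x)$ for which there are $s_j\to0^+$ and $(x^j,p^j,\nu^j)\to(x,p,\nu)$ such that
\begin{equation}\label{S}
x^j\in Z,\qquad \sigma(x^j,p^j+s_j\nu^j_a)=o(s_j^2),\quad a=0,\dots,d.
\end{equation}
A diagonal argument shows that $\mathcal S_d$ is closed in $\mathcal O_d$. On $\mathcal S_d$ we have $x\in Z$ and $p\in\partial u(x)$.

For convex solutions, growth faster than quadratic at singular points is the basis of Mooney's partial regularity theorem \cite{Mo}. The next lemma finds such growth without any contact segment being available. Its test function is a relative of the polar volume, whose convexity along shadow systems is known from \cite{CG}.

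\begin{lemma}\label{wide}
If $d=2$, or $u\in C^{1,\alpha}(\Omega)$ with $\alpha>1-2/d$, then $\mathcal S_d$ has a point over every $x_0\in Z$.
\end{lemma}

\begin{proof}
Suppose there is no point over $x_0$, and take $x_*=x_0$. Consider the bounded convex sets
$$P_h(x)=\{p:\sigma(x,p)\le h\}.$$
There are $K$ and $r'<r$ such that, for $x\in Z_0=Z\cap\bar B_{r'}(x_0)$ and all small $h$, the set $P_h(x)$ contains no $d$-dimensional disc of radius $K\sqrt h$. Otherwise we could find such discs with $K=j$, $x^j\to x_0$ and $h_j\le j^{-4}$. A subsequence would satisfy \eqref{S} with $s_j=j\sqrt{h_j}$ and orthonormal $\nu^j_1,\dots,\nu_d^j$.

By John's lemma, after increasing $K$, there is a subspace $\Pi=\Pi(x,h)$ of dimension $n-d+1$ such that the projection of $P_h(x)$ onto $\Pi$ has diameter at most $K\sqrt h$.

\emph{Step 1. Volume estimates.} Fix $x\in Z_0$ and let
$$U(y)=u(x+y)-u(x)+\tfrac M2|y|^2,\qquad |y|\le r.$$
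This is a convex function with Legendre transform $\sigma(x,\cdot)$. Put
$$G_h(x)=\{y:|y|\le r/2,\ U(2y)-2U(y)\le4h\}.$$
We claim that there are numbers $V_h>0$ with the following property. For each $\Lambda>1$ one can choose arbitrarily small $h_1,\dots,h_J$ so that, for every $x\in Z_0$,
\begin{equation}\label{vol}
\begin{aligned}
|P_{7h_j}(x)|&\le CV_{h_j}&&\text{for all }j,\\
|G_{h_j}(x)|&\ge c\Lambda h_jV_{h_j}&&\text{for at least half of the }j.
\end{aligned}
\end{equation}

Let $p_0\in\partial u(x)$ and $\Delta=\Pi\cap\bar B_{\sqrt h/K}$. Given any $p$, set $t=\max\{1,\sigma(x,p)/h\}$. By convexity $p_0+(p-p_0)/t\in P_h(x)$, so for $y\in\Delta$,
$$(p-p_0)\cdot y\le th\le\sigma(x,p)+h.$$
Hence $U\le p_0\cdot y+h$ on $\Delta$. Consequently, for any $p_1\in P_h(x)$,
\begin{equation}\label{flat}
U(y)\le p_1\cdot y+2h
\end{equation}
on $\Delta$, while $U\ge p_1\cdot y-h$ everywhere. If \eqref{flat} holds on a set, then it holds on its convex hull $\mathcal C$, and $\frac12\mathcal C\subset G_h(x)$.

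Suppose first that $d=2$. Take $V_h=h^{(n-1)/2}$, so that the first inequality in \eqref{vol} is clear. Let $h_j=2^{-j}h_0$, with $\Lambda h_0$ small, and $t_j=\Lambda h_j$. For each coordinate vector $e_i$, the nonnegative numbers
$$\frac{U(2t_je_i)-2U(t_je_i)}{2t_j}=\frac{U(t_{j-1}e_i)}{t_{j-1}}-\frac{U(t_je_i)}{t_j}$$
have sum at most $2\operatorname{Lip}U$. Therefore, with at most $C\Lambda$ exceptional $j$,
$$U(2t_je_i)-2U(t_je_i)\le h_j\quad\text{for all }i.$$
For such a $j$ and $h=h_j$, choose $e_i$ at distance at least $n^{-1/2}$ from the hyperplane $\Pi$. Let $y_1=t_je_i$ and $p_1\in\partial U(y_1)$. Then
$$0\le\sigma(x,p_1)=p_1\cdot y_1-U(y_1)\le U(2y_1)-2U(y_1)\le h.$$
So $p_1\in P_h(x)$, and \eqref{flat} holds at $y_1$ as well as on $\Delta$. The cone over $\Delta$ with vertex $y_1$ has volume at least $c\Lambda hV_h$. This proves \eqref{vol} with $J\ge2C\Lambda$.

In the H\"older case, $U\le p_0\cdot y+h$ on the ball $B_\ell$ with $\ell=ch^{1/(1+\alpha)}$. It follows that $P_{7h}(x)\subset\bar B_{8h/\ell}(p_0)$, and the first inequality in \eqref{vol} holds with
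$$V_h=h^{(n-d+1)/2}(h/\ell)^{d-1}.$$
Taking $p_1=p_0$ and the convex hull of $\Delta\cup B_\ell$, we get
$$\frac{|G_h(x)|}{hV_h}\ge c\,\frac{\ell^{2(d-1)}}{h^d}.$$
The right side tends to infinity as $h\to0$, because $\alpha>1-2/d$. So \eqref{vol} holds with $J=1$.

\emph{Step 2. A convex test function.} Fix $k$ so large that $|u_k-u|\le\frac13\min_jh_j$ on $B_{2r}(x_0)$. For $h=h_j$ define
$$
Q_h(x,z)=\int\chi\big(\sigma_k(x,z,p)/h\big)\,dp,\qquad\chi(s)=(6-s)_+^4.
$$
For $x\in Z_0$, this function is $C^2$ near $(x,u(x))$, and $0\le Q_h\le C|P_{7h}(x)|$ at that point.

We differentiate $Q_h$ along a characteristic as in Lemma \ref{key}, after making the change of variable \eqref{pt}. Its Jacobian $\mathcal J$ is a polynomial in $t$ with bounded coefficients, equal to $1$ at $t=0$. Thus
$$
\ddot Q_h=\int\Big(\chi''\frac{\dot\sigma_k^2}{h^2}+\chi'\frac{\ddot\sigma_k}h+2\chi'\frac{\dot\sigma_k}h\dot{\mathcal J}+\chi\ddot{\mathcal J}\Big)dp.
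$$
We have $\chi'\le0$, and $(\chi')^2\le C\chi''$ on $[-1,\infty)$. So \eqref{keyest} gives
$$
\ddot Q_h\ge\frac1h\int|\chi'|\frac\mu{1+\mu}\,dp-C|P_{7h}(x)|.
$$
In the last integral substitute $p=Du_k(x+y)+My$. Let $U_k$ be defined as $U$, with $u_k(x+y)$ in place of $u(x+y)$. For $y\in G_h(x)$,
$$\sigma_k=y\cdot DU_k(y)-U_k(y)\le U_k(2y)-2U_k(y)\le5h,$$
so $|\chi'|\ge4$ there. Moreover
$$\frac\mu{1+\mu}\det(D^2u_k+MI)\ge\frac\mu{1+\mu}\det(w+I)\ge\det w\ge c.$$
Hence
$$\ddot Q_h\ge c\,|G_h(x)|/h-C|P_{7h}(x)|.$$

Now let $\phi=J^{-1}\sum_jQ_{h_j}/V_{h_j}$. By \eqref{vol}, for all $x\in Z_0$ and $\bar p\in\partial u(x)$,
$$0\le\phi(x,u(x))\le C_1,\qquad H[\phi](x,u(x),\bar p)\ge(c\Lambda-C)I,$$
with constants independent of $\Lambda$. The function $\phi(\cdot,u)-2C_1|x-x_0|^2/r'^2$ attains its maximum over $Z_0$ inside $B_{r'}(x_0)$. For large $\Lambda$ this contradicts Lemma \ref{max}.
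\end{proof}

On $\mathcal O_{n-1}$ let $\xi\neq0$ be the cross product of $\nu_1,\dots,\nu_{n-1}$, and let $X$ be the vector field
\begin{equation}\label{X}
\dot x=\xi,\qquad\dot z=p\cdot\xi,\qquad\dot p=A\xi,\qquad\dot\nu_a=F\nu_a,\qquad\text{where }F_{il}=A^l_{ij}\xi_j.
\end{equation}
Then $\dot\xi=(\operatorname{tr}F)\xi-F^T\xi$, and $(F^T\xi)_l=A^l_{ij}\xi_i\xi_j$. So the integral curves of $X$ project to characteristics.

\begin{lemma}\label{inv}
The set $\mathcal S_n$ is empty. If $n\ge3$, every integral curve of $X$ which meets $\mathcal S_{n-1}$ is contained in it.
\end{lemma}

\begin{proof}
Let $d$ be $n$ or $n-1$, and let $\theta_*\in\mathcal S_d$ lie over $x_*$. Let $f_0$ be any $C^2$ function which vanishes at $\theta_*$ and is negative at the other nearby points of $\mathcal S_d$. Given $\Lambda>1$, put $f=f_0+\Lambda f_0^2$. Choose a compact neighbourhood $\mathcal K$ of $\theta_*$ on which $|\Lambda f_0|\le1$ and $|f|\le1/4$, and such that $f<0$ on $\mathcal S_d\cap\mathcal K\setminus\{\theta_*\}$.

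Take a sequence \eqref{S} for $\theta_*$, and $\varepsilon_j\to0^+$ such that the values of $\sigma$ in \eqref{S} are at most $\varepsilon_j^2s_j^2$. Set $h_j=\varepsilon_js_j^2$, and choose $k=k(j)\to\infty$ with $|u_k-u|\le\varepsilon_jh_j$ on $B_{2r}(x_*)$. Writing $p_a=p+s_j\nu_a$, let $\theta_j$ maximize
$$
\Psi_j(\theta)=f(\theta)+\sum_{a=0}^d\exp\big(-\sigma_k(x,z,p_a)/h_j\big)
$$
over $\mathcal K\cap\{x\in Z,\ z=u(x)\}$.

The maximum is at least $d+1-o(1)$, and each exponential is at most $1+o(1)$. Hence $f(\theta_j)\ge-o(1)$, and each exponential at $\theta_j$ is at least $3/4-o(1)$. In particular $|\sigma_k(x,z,p_a)|\le h_j$ there for large $j$. Every limit point of $\theta_j$ therefore lies in $\mathcal S_d$ and has $f\ge0$, so $\theta_j\to\theta_*$.

Let $(x,z,p_0,\dots,p_d)$ now denote the coordinates of $\theta_j$. In these coordinates $\partial\Psi_j/\partial p_a=0$ at $\theta_j$. Apply Lemma \ref{max} to the function of $(x',z')$ obtained from $\Psi_j$ by substituting $p_a+A(x,z,p_a)(x'-x)$ for each $p_a$. We obtain $\bar p$ and $\zeta$ such that this function has nonpositive second derivative along the corresponding characteristic. Since $\partial\Psi_j/\partial p_a=0$, that derivative is unchanged if each $p_a$ moves instead by \eqref{pt}.

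For the resulting curve $\theta(t)$ we have, at $t=0$,
$$
\dot\nu_a=\frac{A(x,z,p_a)-A(x,z,p_0)}{s_j}\,\zeta,\qquad\ddot\nu_a=\frac{b(p_a)-b(p_0)}{s_j}.
$$
Thus $\dot\theta$ and $\ddot\theta$ are bounded, and $\ddot f\ge2\Lambda\dot f_0^2-C$. By \eqref{keyest}, the second derivative of each exponential is at least $\dot\sigma_k^2/(6h_j^2)-C$. It follows that
\begin{equation}\label{hopf}
2\Lambda\dot f_0^2+\frac1{6h_j^2}\sum_{a=0}^d\dot\sigma_k(x,z,p_a)^2\le C,
\end{equation}
with $C$ independent of $j$ and $\Lambda$.

The first estimate in \eqref{keyest} now gives $(\bar p-p_a)\cdot\zeta=O(\sqrt{h_j})=o(s_j)$ for every $a$. Hence
$$(\bar p-p_0)\cdot\zeta\to0,\qquad\nu_a\cdot\zeta\to0\quad(a=1,\dots,d).$$
This is impossible when $d=n$. Taking $f_0=-|\theta-\theta_*|^2$, we conclude that $\mathcal S_n$ is empty.

When $d=n-1$, a subsequence has $\zeta\to\pm\xi/|\xi|$ and so $\dot\theta\to\pm X(\theta_*)/|\xi|$. Passing to the limit in \eqref{hopf} and then letting $\Lambda\to\infty$, we obtain $Xf_0(\theta_*)=0$.

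Suppose that an open ball with centre $\theta'$ is disjoint from $\mathcal S_{n-1}$ and has $\theta_*$ on its boundary. The choice
$$f_0=|\theta_*-\theta'|^2-|\theta-\theta'|^2-|\theta-\theta_*|^2$$
shows that $X(\theta_*)$ is orthogonal to $\theta_*-\theta'$. By Bony's theorem \cite[Th\'eor\`eme 2.1]{Bo}, a locally Lipschitz vector field with this property, for all such balls, leaves a relatively closed subset of an open set invariant. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prop}]
Part (ii) follows from Lemmas \ref{wide} and \ref{inv} with $d=n$.

For part (i), Lemma \ref{wide} gives a point of $\mathcal S_{n-1}$ over the given point of $Z$. By Lemma \ref{inv}, the maximal integral curve of $X$ through it stays in $\mathcal S_{n-1}$. In particular $(x,z,p)$ stays in $\mathcal U_0$. Parametrized by the length of $x$, the equation for the $\nu_a$ in \eqref{X} is a linear system with bounded coefficients. On finite intervals the $\nu_a$ therefore remain bounded and uniformly independent. So the curve can end at finite length only by tending to $\partial\Omega$.
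\end{proof}

\section{Application to second derivative estimates and Gauss curvature}

For an elliptic solution $u$, define a modulus of strict convexity by
$$
\omega[u](x,\ell)=\inf\max_t|u(x(t))-z(t)|.
$$
The infimum is taken over characteristics of length $\ell$ which start at $J_1[u](x)$ and lie over $\Omega$. In three dimensions we then have, for every regular $A$, a counterpart of the interior estimate proved for generated Jacobian equations in \cite[Theorem 2.2]{T2}.

\begin{theorem}\label{interior}
Let $n=3$, $\Omega'\subset\subset\Omega''\subset\subset\Omega$ and $0<\ell<\operatorname{dist}(\Omega'',\partial\Omega)$. Let $u\in C^4(\Omega)$ be an elliptic solution of \eqref{MA} with $\omega[u](\cdot,\ell)\ge\omega_0>0$ in $\Omega''$. Then
$$\sup_{\Omega'}|D^2u|\le C,$$
where $C$ depends on $A,\mathcal U,\mathcal U_0,|\log B|_{2;\mathcal U_0}$, the domains, $\ell$ and $\omega_0$.
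\end{theorem}

\begin{proof}
Otherwise there is a convergent sequence $u_k\to u$ of such solutions whose singular set contains a point $x_0\in\bar\Omega'$. Theorem \ref{prop} gives a characteristic of length $\ell$, starting at some $(x_0,u(x_0),p)$ with $p\in\partial u(x_0)$, on which $z=u(x)$. Choose $x_k\to x_0$ with $Du_k(x_k)\to p$. The characteristics starting at $J_1[u_k](x_k)$ in the same direction converge to this one. Hence $\omega[u_k](x_k,\ell)\to0$, a contradiction.
\end{proof}

The global estimate of Trudinger and Wang \cite[Theorem 3.1]{TW} assumes a barrier $\varphi(x)$ with $H[\varphi]\ge I$ on the jets of the solution over all of $\Omega$. For $n=3$ we can replace this by convexity of the boundary and the absence of trapped characteristics.

Let $\Omega$ have a $C^2$ defining function $\varphi$, negative in $\Omega$. We call $\Omega$ \emph{uniformly $A$-convex} if $H[\varphi]$ is positive definite on vectors tangent to $\partial\Omega$, at all points of $\mathcal U_0$ over $\partial\Omega$.

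\begin{theorem}\label{global}
Let $n=3$ and let $\Omega$ be uniformly $A$-convex. Suppose that $\mathcal U_0$ contains no characteristic over $\Omega$ of infinite length in both directions. Then every elliptic solution $u\in C^4(\Omega)\cap C^2(\bar\Omega)$ of \eqref{MA} satisfies
$$\sup_\Omega|D^2u|\le C\big(1+\sup_{\partial\Omega}|D^2u|\big),$$
where $C$ depends on $A,\mathcal U,\mathcal U_0,|\log B|_{2;\mathcal U_0}$ and $\Omega$.
\end{theorem}

\begin{proof}
Otherwise there is a locally uniformly convergent sequence of solutions with
$$\sup_\Omega|D^2u_k|/m_k\to\infty,\qquad m_k=1+\sup_{\partial\Omega}|D^2u_k|.$$
Replacing $\varphi$ by $e^{K\varphi}-1$ with $K$ large, we may assume that $H[\varphi]>0$ on the part of $\mathcal U_0$ near $\partial\Omega$. For $x_1\in\partial\Omega$ and small $r$, apply Lemma \ref{pog} in $\Omega\cap B_r(x_1)$ with $\phi=\varphi-|x-x_1|^4+r^4/2$. This bounds $|D^2u_k|/m_k$ near $x_1$. Hence $Z$ is nonempty and compact. Theorem \ref{prop} now gives a characteristic in $\mathcal U_0$ of infinite length in both directions, contrary to hypothesis.
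\end{proof}

Next let $\mathcal M$ be a smooth Riemannian manifold of dimension $n+1$. Take local coordinates $(x,z)$, with Christoffel symbols $\Gamma^1,\dots,\Gamma^n$ and $\Gamma^0$ respectively. The second fundamental form of the graph $z=u(x)$, for the upward normal, is a positive multiple of $D^2u-A$, where
\begin{equation}\label{gaussA}
A\xi\cdot\xi=p_l\Gamma^l(\hat\xi,\hat\xi)-\Gamma^0(\hat\xi,\hat\xi),\qquad\hat\xi=(\xi,p\cdot\xi).
\end{equation}
So prescribing the Gauss curvature, that is, the product of the principal curvatures, gives an equation \eqref{MA}.

The vector $\hat\xi$ does not change when $p$ moves orthogonally to $\xi$. Hence \eqref{reg} holds, with equality. Differentiating \eqref{gaussA} in $p$ gives $A^l_{ij}\xi_i\xi_j=\Gamma^l(\hat\xi,\hat\xi)+\varkappa\xi_l$ for a scalar $\varkappa$. Thus $Y=(x,z)$ satisfies $\ddot Y+\Gamma(\dot Y,\dot Y)=-\varkappa\dot Y$ along solutions of \eqref{char}, and characteristics project to geodesics.

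Let $\Sigma_k\subset\mathcal M$ be smooth hypersurfaces with positive definite second fundamental forms and Gauss curvatures $\psi_k|_{\Sigma_k}$, where the functions $\log\psi_k$ are locally bounded in $C^2(\mathcal M)$. We say that $\Sigma_k\to\Sigma$ if, in some chart about each point of $\Sigma$, they are graphs as above of uniformly Lipschitz functions, converging uniformly to a function whose graph is $\Sigma$.

\begin{corollary}\label{gauss}
Let $\dim\mathcal M=4$ and $\Sigma_k\to\Sigma$. Then the set of points near which the second fundamental forms of $\Sigma_k$ are unbounded is the union of the geodesic segments contained in $\Sigma$. Every such segment extends in $\Sigma$ beyond each of its endpoints.

In particular, the convergence is locally in $C^2$ if $\Sigma$ contains no geodesic segment, or if $\Sigma$ is compact without boundary and contains no complete geodesic.
\end{corollary}

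\begin{proof}
By Theorem \ref{prop}, each singular point lies on a geodesic in $\Sigma$. Conversely, such a geodesic cannot meet the regular set, where $\Sigma$ is $C^2$ with positive definite second fundamental form.

To prove the extension property, take a chart about an endpoint of a segment. Let $Z'\subset Z$ be the projection of a short open subarc in this chart, closed in a small ball $\Omega'$. Along the subarc, $\bar p\cdot\dot x=\dot z$ for every $\bar p\in\partial u(x)$. So the characteristic with initial slope $\bar p$ and direction $\dot x$ follows the subarc, and $Z'$ satisfies the conclusion of Lemma \ref{max}.

Lemmas \ref{wide} and \ref{inv} therefore apply to $Z'$ in $\Omega'$. They give an integral curve of $X$ running along $Z'$ and lying in the set $\mathcal S_2$ of $Z'$. That set is contained in the set $\mathcal S_2$ of $Z$. By Lemma \ref{inv} for $Z$, the curve continues over $Z$ past the endpoint.
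\end{proof}

For example, in a complete simply connected four-manifold without conjugate points, every compact limit without boundary is regular. No strictly convex function on the manifold is needed.

\section{Counterexamples in higher dimensions}

In Pogorelov's singular solutions \cite{Po}, the second fundamental form degenerates along straight lines. In the following example it degenerates along curves which are not geodesics.

\begin{theorem}\label{example}
Let $n\ge4$ and $\alpha=1-2/(n-1)$. There is a real analytic Riemannian manifold of dimension $n+1$ containing smooth hypersurfaces $\Sigma_k\to\Sigma$, with positive definite second fundamental forms and Gauss curvature $1$, such that:
\begin{itemize}
\item[(a)] $\Sigma$ is of class $C^{1,\alpha}$, and is not $C^{1,1}$ at any point of a two-dimensional torus;
\item[(b)] $\Sigma$ contains no geodesic segment.
\end{itemize}
Hence the exponent in Theorem \ref{prop}{\rm(i)} is sharp. Moreover, the analogues of Theorems \ref{interior} and \ref{global} and of Corollary \ref{gauss} are false for every $n\ge4$.
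\end{theorem}

\begin{proof}
Let $m=n-2\ge2$. On $\mathbb T^2\times\mathbb R^m\times\mathbb R$, with $2\pi$-periodic coordinates $(s,t)$ and coordinates $(y,z)$, write $\rho=|y|$ and take the metric
$$
g=e^{\rho^2-2z}ds^2+e^{\rho^2-z^2+2\sin(s+t)}dt^2+|dy|^2+dz^2.
$$
A graph $z=u(\rho)$ has upward normal $N=(\partial_z-u'\partial_\rho)/W$, where $W=\sqrt{1+u'^2}$. The directions $\partial_s$ and $\partial_t$ are principal, with curvatures $-\frac12N(\log g_{ss})$ and $-\frac12N(\log g_{tt})$. The other principal curvatures are those of a Euclidean hypersurface of revolution. So the principal curvatures are
$$
\frac{1+\rho u'}W,\qquad\frac{u+\rho u'}W,\qquad\frac{u''}{W^3},\qquad\frac{u'}{\rho W}\quad(m-1\text{ times}).
$$
With $q=u+\rho u'$ and $u'(0)=0$, the condition that their product equal $1$ becomes
\begin{equation}\label{ode}
u'(\rho)^m=m\int_0^\rho\frac{r^{m-1}W^{n+2}}{(1+ru')\,q}\,dr.
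\end{equation}

Prescribe $u(0)=\varepsilon\in(0,1)$. A contraction argument for $u'/\rho$ solves \eqref{ode} near $\rho=0$. The solution $u_\varepsilon$ is a $C^2$ function of $y$ with $u_\varepsilon''(0)=\varepsilon^{-1/m}$, and it is smooth by elliptic regularity.

As long as $\rho\le1$ and $u'\le1$, we have $u''>0$ and $q$ is increasing. So \eqref{ode} gives $u'^m\ge\rho^m/(2q)$. Since $q\ge\rho u'$ and $1+\alpha=2m/(m+1)$, it follows that
$$q\ge c\rho^{1+\alpha}.$$
We insert this in \eqref{ode} and use $m-1-\alpha=m\alpha>0$. This gives $u'\le C\rho^\alpha$, and then $q\le\varepsilon+C\rho^{1+\alpha}$. Therefore all $u_\varepsilon$ exist on a fixed interval $[0,\rho_0]$, where
$$
c\rho\,(\varepsilon+\rho^{1+\alpha})^{-1/m}\le u_\varepsilon'\le C\rho^\alpha.
$$

Along a sequence $\varepsilon_k\to0$, the solutions converge in $C^1[0,\rho_0]$, and smoothly away from $\rho=0$. The limit $u_0$ satisfies
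$$u_0(0)=0,\qquad c\rho^\alpha\le u_0'\le C\rho^\alpha,\qquad0<u_0''\le C\rho^{\alpha-1}.$$
Its graph $\Sigma$ thus satisfies (a), with singular torus $S=\{\rho=0,\ z=0\}$.

Away from $S$ the second fundamental form of $\Sigma$ is positive definite, so a geodesic in $\Sigma$ must lie in $S$. On $S$ the geodesic equation for $z$ reads $\ddot z=-\dot s^2$, which forces $\dot s=0$. The equation for $s$ then reads $\cos(s+t)\dot t^2=0$, which forces $t$ to be constant. This proves (b), and the failure of Corollary \ref{gauss}.

Identify $\Omega=\mathbb T^2\times B_{\rho_0}$ with a tubular neighbourhood of a torus in $\mathbb R^n$. The functions $u_{\varepsilon_k}$ solve one fixed equation \eqref{MA} with smooth regular $A$. Let $\mathcal U_0$ be the compact set formed by their jets and those of $u_0$ over $\bar\Omega$. None of these graphs contains a geodesic segment. By compactness, for small $\ell$ the moduli $\omega[u_{\varepsilon_k}](\cdot,\ell)$ have a common positive lower bound on compact subsets of $\Omega$. So Theorem \ref{interior} fails.

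Finally, $\mathcal U_0$ contains no characteristic at all. Otherwise, by Baire's theorem, a subarc would project into one of the countably many graphs. Along geodesics,
$$(\rho^2)\ddot{\ }=2|\dot y|^2+2\rho^2(g_{ss}\dot s^2+g_{tt}\dot t^2),$$
so $\Omega$ is uniformly $A$-convex. The second derivatives of $u_{\varepsilon_k}$ are bounded on $\partial\Omega$ and unbounded in $\Omega$. So Theorem \ref{global} fails as well.
\end{proof}

\begin{remark}
The construction breaks down for $n=3$, where $m=1$, because the integral of $r^{m-1}/r^{1+\alpha}=1/r$ diverges. This borderline behaviour is the reason for the averaging over scales in Lemma \ref{wide}.
\end{remark}

\begin{remark}
If we delete the variable $s$ and take $m=2$ and $g=e^{\rho^2-z^2}dt^2+|dy|^2+dz^2$, the same estimates apply with $n=3$. The second derivatives then blow up along the closed geodesic $\rho=z=0$. So the hypothesis on trapped characteristics cannot be omitted from Theorem \ref{global}.
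\end{remark}

\end{document}
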